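\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gin}{\mathrm{Gin}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\title{On the local equilibrium of Coulomb Brownian particles\\ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dyson conjectured that Brownian particles with Coulomb repulsion reach local
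equilibrium on the microscopic time scale, however many particles there are.
For the logarithmic gas on the line this was proved using convexity, which fails
in higher dimensions. We prove an averaged form of the conjecture in every
dimension $d\ge2$ and at every temperature, for all initial states whose energy is
within $O(N)$ of the minimum. The total time spent away from local equilibrium is
bounded independently of $N$. In the plane at the determinantal temperature, the
local statistics converge to those of the Ginibre process, and there is no other
stationary Gibbs state of finite energy. We first use the variational form of the
force dissipation and a localized virial identity to show that the electric field
has no large-scale part. We then compare the system with an equilibrium copy by
exchanging their particles in a cube.
\end{abstract}

\section{Introduction}

A large system of interacting particles can be out of equilibrium in two ways.
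Its density can differ from the equilibrium density, and its particles can be
wrongly arranged on the scale of their mutual distances. Mean field theory deals
with the first defect. Concerning the second, Dyson \cite{Dyson} conjectured for
his gas on the line that the local statistics relax on the microscopic time
scale. The proof of this conjecture became a basic step in the universality
theory of random matrices \cite{ESY,ESYY,LSY}.

We study the same question for Coulomb particles in $\R^d$, $d\ge2$:
\begin{equation}\label{eq:particles}
 \dd X_i=-\nabla_iH(X)\,\dd t+\sqrt{2/\beta}\,\dd B_i,\qquad
 H(X)=\sum_{i<j}g(x_i-x_j)+\sum_i\frac{|x_i|^2}{2d}.
\end{equation}
Here $1\le i\le N$, the inverse temperature $\beta>0$ is fixed, and the $B_i$ are
independent Brownian motions, independent of $X(0)$. The kernel solves
$-\Delta g=\delta_0$: it is $-\frac1{2\pi}\log|x|$ if $d=2$ and a positive
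multiple of $|x|^{2-d}$ if $d\ge3$. In these units the gas fills the ball
$\Sigma=B(0,L)$ of volume $N$ with density one. After dividing lengths by
$N^{1/d}$, \eqref{eq:particles} is a mean field system with noise of size
$N^{-1/d}$. At this temperature, neighboring particles stay strongly correlated
as $N\to\infty$.

The invariant law is the Gibbs measure $G\propto e^{-\beta H}\dd X$. Let $F_t$ be
the law of $X(t)$, averaged over permutations of the labels. For a law $F$ of $N$
points, define its \emph{local law}
\begin{equation}\label{eq:locallaw}
 \bar F=\text{law of the point set }X-z,\qquad
 X\sim F,\quad z\text{ uniform in }\Sigma\text{ and independent of }X.
\end{equation}
One expects $\bar F_t$ to be an equilibrium state once $t\gg1$. When $d=2$ and
$\beta=4\pi$ (the value $2$ in the usual normalization), $G$ is the complex
Ginibre ensemble \cite{Ginibre}. The expected limit is then the Ginibre process
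$\Gin$, the stationary determinantal process with kernel
$e^{\pi x\bar y-\pi(|x|^2+|y|^2)/2}$.

Two methods are available for questions of this kind. On the line the energy is
convex, and Erd\H{o}s, Schlein, Yau and Yin \cite{ESY,ESYY} used this to prove
Dyson's conjecture after averaging over the observation point. The averaging was
later removed; see Landon, Sosoe and Yau \cite{LSY}. The second method goes back
to Holley \cite{Holley} and to Guo, Papanicolaou and Varadhan \cite{GPV}. It shows
that a small entropy production forces the law in a fixed cube to be nearly
Gibbsian, given the exterior. It was applied to Brownian particles by Varadhan
\cite{Varadhan} and Uchiyama \cite{Uchiyama}. It needs no convexity, but it uses
that the exterior contributes only a surface term to the energy of a large cube.

For the Coulomb gas in $d\ge2$ both properties fail. The energy is not convex, and
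the interaction of a cube with its exterior can be as large as its volume. Bolley,
Chafa\"i and Fontbona \cite{BCF} proved a Poincar\'e inequality for the planar
dynamics at fixed $N$, and Lu and Mattingly \cite{LM} proved geometric ergodicity
of the kinetic version, also at fixed $N$. A spectral gap uniform in $N$ would not
directly answer the question either, since the initial $\chi^2$ distance is
typically exponentially large in $N$. The modulated energy method
\cite{Serfaty,BJW,Rosenzweig} gives convergence of the density, but does not
identify the local statistics. The microscopic results of Lebl\'e and Serfaty
\cite{LS}, Armstrong and Serfaty \cite{AS} and Lebl\'e \cite{Leble} concern the
Gibbs measure, and Osada \cite{Osada} constructed the infinite Ginibre dynamics
in equilibrium. We know of no earlier proof of local relaxation for
\eqref{eq:particles} that is uniform in $N$ and valid at every temperature.

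Our starting point is an idea of Li and Liu \cite{LL}, who used it to complete the
proof of propagation of chaos begun in \cite{LLY}. They keep the squared total
force in the dissipation, linearize it by quadratic duality, and use the
symmetrization of a localized virial identity to tame the pair forces. In
\cite{LL} the noise is of order one in mean field units, and the difficulty lies
at short distances. Here the same mechanism controls long distances.

The proof has two steps. First, we test the dissipation against a truncation of
the coarse-grained electric field. The virial identity makes all the microscopic
forces cancel, and shows that this field is small. Second, we exchange the
particles in a large cube with those of an independent equilibrium sample. Because
the coarse fields are small, the cut can be made at a cost that is negligible
compared with the volume. This exchange replaces the screening construction of
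\cite{SS,LS,AS}; swapping parts of two samples is a familiar device for lattice
models \cite{Sheffield}. Write $Q_\ell=[-\ell/2,\ell/2)^d$. We prove the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $\beta>0$ and $K>0$, and assume that
\begin{equation}\label{eq:initial}
 \E H(X(0))\le\inf H+KN .
\end{equation}
For every $\eps>0$ there is $\ell_0$ with the following property. For each
$\ell\ge\ell_0$ there are $T$ and $N_0$, depending only on $d,\beta,K,\eps,\ell$,
such that for $N\ge N_0$ and all $t\ge0$ outside a set of Lebesgue measure at
most $T$,
\begin{equation}\label{eq:comparison}
 \bar F_t(\mathcal A)\le e^{\eps\ell^d}\,\bar G(\mathcal A)+\eps
 \quad\text{for every event $\mathcal A$ determined by the points in $Q_\ell$.}
\end{equation}
If $d=2$ and $\beta=4\pi$, then for all $\eps,r>0$ there are $T$ and $N_0$,
depending only on $K,\eps,r$, such that for $N\ge N_0$ and all $t\ge0$ outside a
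set of measure at most $T$,
\begin{equation}\label{eq:ginibre}
 \E\left|\frac1N\int_\Sigma\Phi(X(t)-z)\,\dd z-\Gin(\Phi)\right|\le\eps
\end{equation}
for every measurable $\Phi$ with $|\Phi|\le1$ that is determined by the points in
$Q_r$. In particular, $T_N^{-1}\int_0^{T_N}\bar F_t\,\dd t\to\Gin$ in total
variation on bounded sets whenever $T_N\to\infty$, however slowly.
\end{theorem}

Inequality \eqref{eq:comparison} says that local behavior which is a large
deviation in equilibrium is unlikely for the dynamics. This is the form of local
equilibrium that allows for coexisting phases, which are not ruled out at general
$\beta$. It gives convergence of every local observable for which there is no
first-order transition (Proposition~\ref{pro:tangent}). The proof also shows that
$\Gin$ is the only stationary Gibbs state of finite energy at its temperature
(Proposition~\ref{pro:unique}).

No bound on the initial entropy is assumed. Condition \eqref{eq:initial} holds for
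ground states, for the Gibbs measure at any other temperature, and, if $d\ge3$,
for independent uniform points in $\Sigma$. It does not cover independent points
in the plane, or a wrong macroscopic profile. We obtain no rate, and we do not
remove the average over $z$ or the exceptional set of times.

Section~\ref{sec:field} bounds the dissipation and the large-scale field.
Section~\ref{sec:local} carries out the exchange and proves the local equilibrium.

\section{The force dissipation and the large-scale field}\label{sec:field}

In this section $C$ depends only on $d$, $\beta$ and $K$. We begin with the usual
splitting of the energy \cite{SS,AS}. Fix a smooth radial probability density
$\sigma$ supported in $B(0,1/2)$, and put
\[
 g_1=g*\sigma*\sigma,\qquad f=g-g_1 .
\]
By Newton's theorem, $f\ge0$ and $f=0$ outside the unit ball. Moreover $f$ is
integrable, tends to $+\infty$ at the origin, and satisfies
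$|x||\nabla f|\le C(1+f)$. For a configuration $X$, let
\begin{equation}\label{eq:field}
 \mu=\sum_i\delta_{x_i},\qquad h=g*\sigma*(\mu-\mathbf1_\Sigma),\qquad b=-\nabla h .
\end{equation}
The total charge is zero, so $b\in L^2(\R^d)$ also when $d=2$. For a suitable
constant $c_N$, the function $\zeta=g*\mathbf1_\Sigma+|x|^2/(2d)-c_N$ vanishes on
$\Sigma$, and a radial computation gives $\zeta\ge\dist(x,\Sigma)^2/(2d)$. With
$H_*=Nc_N-\frac12\iint_{\Sigma^2}g$ we have
\begin{equation}\label{eq:split}
 H-H_*=\sum_{i<j}g(x_i-x_j)-\sum_i g*\mathbf1_\Sigma(x_i)
 +\frac12\iint_{\Sigma^2}g+\sum_i\zeta(x_i).
\end{equation}
Inserting $g=g_1+f$ gives
\begin{equation}\label{eq:energy}
 |H-H_*-\cE|\le CN,\qquad
 \cE:=\frac12\int|b|^2+\sum_{i<j}f(x_i-x_j)+\sum_i\zeta(x_i)\ge0 .
\end{equation}
Let $n(x)=\mu(B(x,2d))$. Tiling space by cubes so small that $f(x-y)\ge1$ for $x,y$
in the same cube, we find
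\begin{equation}\label{eq:count}
 \int n^2\,\dd x\le C(N+\cE).
\end{equation}
Finally, the relative Fisher information is
\[
 I(F)=4\int|\nabla\sqrt{F/G}|^2\,\dd G=\E_F|\nabla\log(F/G)|^2 ,
\]
where gradients are taken on the open set $\mathcal O$ of configurations without
collisions.

\subsection{Bounds that are uniform in time}

\begin{proposition}\label{pro:bounds}
Under \eqref{eq:initial},
\begin{equation}\label{eq:bounds}
 \E_G\cE+\sup_{t\ge1}\E_{F_t}\cE+\int_1^\infty I(F_t)\,\dd t\le CN .
\end{equation}
\end{proposition}

\begin{proof}
For a symmetric density $F$ set
\[
 S(F)=\int F\log(N!\,F),\qquad \mathcal F(F)=S(F)+\beta\,\E_F(H-H_*).
\]
Then $\Ent(F\,|\,G)=\mathcal F(F)-\mathcal F(G)$. Since
$\int e^{-\beta\zeta/2}\le CN$, the entropy inequality gives
$S(F)\ge-\frac\beta2\E_F\sum_i\zeta(x_i)-CN$. Hence
\begin{equation}\label{eq:coercive}
 \mathcal F(F)\ge\tfrac\beta2\E_F\cE-CN .
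\end{equation}

Next divide $\Sigma$ into cells $\Sigma_1,\dots,\Sigma_N$ of volume one. If $d=2$
we take them of bounded diameter: cut each annulus $k^2\le\pi|x|^2<(k+1)^2$ into
sectors, after merging the last incomplete annulus with its neighbor. Put one
uniform point in each cell, independently, and symmetrize. This law has $S=0$. By
\eqref{eq:split}, its mean value of $H-H_*$ is
$-\frac12\sum_i\iint_{\Sigma_i^2}g\le CN$. Consequently $\inf H\le H_*+CN$ and
$\mathcal F(G)\le CN$. With \eqref{eq:coercive}, this bounds $\E_G\cE$.

The function $H$ has compact sublevel sets in $\mathcal O$, and $\Delta H=N$ there.
It\^o's formula, stopped on leaving these sets, shows that the solution of
\eqref{eq:particles} is global. It also gives the force dissipation bound
\[
 \E H(X(1))+\E\int_0^1|\nabla H(X(t))|^2\,\dd t\le\E H(X(0))+N/\beta,
\]
as in \cite{LLY,LL}. Therefore
\begin{equation}\label{eq:forcediss}
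 \E\cE(X(0))+\E\cE(X(1))+\E\int_0^1|\nabla H|^2\,\dd t\le CN .
\end{equation}

We use the squared force to bound the entropy at time one. Condition on
$X(0)=(x_i)$. The entropy of the path law relative to that of
$X(0)+\sqrt{2/\beta}\,B$ is at most $\frac\beta4\E\int_0^1|\nabla H|^2\dd t$
\cite[Proposition 1]{Lehec}. The same bound holds for the symmetrized laws at time
one. Let $\Gamma$ be the density of $\sqrt{2/\beta}\,B_1(1)$. The symmetrized density
of the free motion, multiplied by $N!$, is
\[
 \sum_{\pi}\prod_i\Gamma(y_{\pi(i)}-x_i)\le\prod_j\sum_i\Gamma(y_j-x_i)
 \le\exp\Big(\sum_{i,j}\Gamma(y_j-x_i)\Big).
\]
By Young's convolution inequality and \eqref{eq:count}, the last exponent is at
most $C(N+\cE(X(0))+\cE(Y))$, where $Y=(y_j)$. Average over $X(0)$ and use the
convexity of $S$. Then \eqref{eq:forcediss} yields $S(F_1)\le CN$, and so
$\mathcal F(F_1)\le CN$.

The process is a conservative diffusion, reversible with respect to $G$. Its
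standard entropy dissipation inequality \cite[Section 5.2]{BGL} reads
\[
 \mathcal F(F_t)+\frac1\beta\int_1^tI(F_s)\,\dd s\le\mathcal F(F_1),\qquad t\ge1.
\]
Together with \eqref{eq:coercive}, this proves \eqref{eq:bounds}.
\end{proof}

\subsection{The smallness of the coarse field}

The bound $\cE\le CN$ still allows a field of order one which is nearly constant
over long distances. Such a field would change the energy of a cube by a multiple
of its volume. We exclude it using the dissipation. Let
$\sigma_R=R^{-d}\sigma(\cdot/R)$ and $b_R=\sigma_R*b$.

\begin{proposition}\label{pro:field}
If $F$ is a probability density with $\E_F\cE\le KN$, and $2\le R\le L/4$, then
\begin{equation}\label{eq:coarse}
 \frac1N\,\E_F\int_{B(0,L-2R)}\frac{|b_R|^2}{1+|b_R|}\,\dd x
 \le C\left(\sqrt{\frac{I(F)}N}+\frac1R\right).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $I(F)<\infty$. Let $\ba$ be a $C^1$ vector field with compact support
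in $\mathcal O$. Integration by parts and the quadratic duality
$|v|^2=\sup_a(2a\cdot v-|a|^2)$ give
\[
 I(F)\ge\E_F\big[2(\beta\ba\cdot\nabla H-\dv\ba)-|\ba|^2\big].
\]
Optimizing over multiples of $\ba$, we get
\begin{equation}\label{eq:duality}
 \big|\E_F[\beta\ba\cdot\nabla H-\dv\ba]\big|\le\big(I(F)\,\E_F|\ba|^2\big)^{1/2}.
\end{equation}
This extends to fields for which $\ba$ and $\dv\ba$ are bounded and
$\ba\cdot\nabla H$ is integrable. Indeed, multiply $\ba$ by a cutoff function of
$H/k$. The extra term is at most $Ck^{-1}\E_F|\ba\cdot\nabla H|$, which vanishes as
$k\to\infty$.

We choose a test field that depends on the configuration:
\[
 \ba_i(X)=a(x_i),\qquad
 a=\sigma_R*\Big(\mathbf1_{B(0,L-2R)}\frac{b_R}{1+|b_R|}\Big).
\]
Then $|a|\le1$, $|\nabla a|\le C/R$, and $a$ is supported in $B(0,L-3R/2)$. Since
$\|\nabla^2g*\sigma_R\|_\infty\le CR^{-d}$, the derivative of the function $a$ with
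respect to any one particle is bounded by $CR^{-d}$. Thus
\begin{equation}\label{eq:testfield}
 |\ba|^2\le N,\qquad |\dv\ba|\le CN/R .
\end{equation}

If $x_i$ lies in the support of $a$, then $\zeta$ and $\nabla f*\mathbf1_\Sigma$
vanish near $x_i$. As $\nabla g_1(0)=0$, \eqref{eq:split} gives
\[
 -\nabla_iH=(\sigma*b)(x_i)-\sum_{j\ne i}\nabla f(x_i-x_j).
\]
Since $\nabla f$ is odd, the short-range forces can be symmetrized. By
\eqref{eq:count},
\[
 \Big|\sum_{i<j}[a(x_i)-a(x_j)]\cdot\nabla f(x_i-x_j)\Big|
 \le\frac CR\sum_{i<j}(1+f(x_i-x_j))\mathbf1_{\{|x_i-x_j|\le1\}}
 \le\frac CR(N+\cE).
\]
For the remaining part, use $|\sigma*(a\mu)-a\,(\sigma*\mu)|\le Cn/R$, and
$\sigma*\mu=1+\dv b$ on the support of $a$. This gives
\[
 \sum_ia(x_i)\cdot(\sigma*b)(x_i)
 =\int a\cdot b+\int(a\cdot b)\dv b+O\Big(\frac{N+\cE}R\Big).
\]
Because $b$ is a gradient, we have the localized virial identity
\[
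 \int(a\cdot b)\dv b=-\int\nabla a:\Big(b\otimes b-\frac{|b|^2}2\,\mathrm{Id}\Big)
 =O(\cE/R).
\]
Finally, $\sigma_R$ is even, so $\int a\cdot b$ is the integral in
\eqref{eq:coarse}. We have shown that
\[
 -\ba\cdot\nabla H=\int_{B(0,L-2R)}\frac{|b_R|^2}{1+|b_R|}\,\dd x
 +O\Big(\frac{N+\cE}R\Big).
\]
In particular $\ba\cdot\nabla H$ is integrable. Now \eqref{eq:duality} and
\eqref{eq:testfield} prove \eqref{eq:coarse}.
\end{proof}

\section{The local equilibrium}\label{sec:local}

Theorem~\ref{thm:main} will follow from a statement that does not involve time.

\begin{proposition}\label{pro:static}
Let $K,\eps>0$. There is $\ell_0$ such that for each $\ell\ge\ell_0$ there are
$\delta>0$ and $N_0$ with the following property. If $N\ge N_0$ and $F$ is a
symmetric density with $\E_F\cE\le KN$ and $I(F)\le\delta N$, then
\[
 \bar F(\mathcal A)\le e^{\eps\ell^d}\,\bar G(\mathcal A)+\eps
\]
for every event $\mathcal A$ determined by the points in $Q_\ell$.
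\end{proposition}

\subsection{Comparison with an equilibrium sample}

Let $\Lambda=Q_{2\ell}$. A \emph{local state} is a locally finite set
$X\subset\R^d$, with counting measure $\mu$, together with a smooth field
$b=-\nabla h$ such that $\dv b=\sigma*\mu-1$ on $Q_{3\ell}$. We define $n$ and $b_R$
as before. The exterior potential and the energy of a finite set $Y\subset\Lambda$
are
\begin{gather}
 \phi=\sigma*h-\sum_{x\in X\cap\Lambda}g_1(\cdot-x)
      +\sum_{x\in X\setminus\Lambda}f(\cdot-x),\label{eq:phi}\\
 H_\Lambda(Y)=\sum_{\{y,y'\}\subset Y}g(y-y')+\sum_{y\in Y}\phi(y).\nonumber
\end{gather}
Suppose $|Y|=|X\cap\Lambda|$, and let $\nu$ be the counting measure of $Y$ minus
that of $X\cap\Lambda$. Expanding $g=g_1+f$ gives
\begin{equation}\label{eq:move}
 H_\Lambda(Y)-H_\Lambda(X\cap\Lambda)
 =\int\sigma*h\,\dd\nu+\frac12\iint g_1(x-y)\,\nu(\dd x)\nu(\dd y)+\Delta_f .
\end{equation}
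Here $\Delta_f$ is the change in the sum of $f$ over all pairs of points when
$X\cap\Lambda$ is replaced by $Y$.

An $N$-particle configuration and its field \eqref{eq:field}, seen from a point $z$
with $z+Q_{4\ell}\subset\Sigma$, form a local state. In that case, on $\Lambda$,
\[
 \phi=\sum_{x\in X\setminus\Lambda}g(\cdot-x)+\frac{|\cdot+z|^2}{2d}+\text{constant}.
\]
So $\phi$ depends only on $z$ and $X\setminus\Lambda$, and $H-H_\Lambda(X\cap\Lambda)$
does not depend on the positions of the points in $\Lambda$.

Let $M\ge1$ and $\vartheta,\eta\in(0,1/8)$, and put $R=\eta\ell$. The layer $\cL$ is
the union of the unit lattice cubes that meet
$Q_{(1+\vartheta)\ell+4}\setminus Q_{\ell-4}$. Its volume is at most
$C\vartheta\ell^d$ when $\vartheta\ell\ge1$. We call two local states $(X,b)$ and
$(X',b')$ a \emph{good pair} if they have no common point in $\Lambda$, each of them
satisfies
\begin{gather}
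 \int_{Q_{3\ell}}(|b|^2+n^2)+\sum_{x\in X\cap Q_{3\ell}}\ \sum_{y\in X\setminus\{x\}}f(x-y)
 \le M\ell^d,\qquad \int_{\cL}n^2\le M\vartheta\ell^d,\label{eq:goodA}\\
 \int_\Lambda|b_R|^2\le\eta^2\ell^d,\label{eq:goodB}
\end{gather}
and together they satisfy
\begin{equation}\label{eq:goodC}
 \sum_{x\in X\cap\cL}\ \sum_{x'\in X'\cap\cL}f(x-x')\le M\vartheta\ell^d .
\end{equation}
The next lemma is deterministic. We prove it after the proposition.

\begin{lemma}\label{lem:exchange}
Given $M\ge1$ and $\eps'>0$, there are $\vartheta,\eta$ and $\ell_1$ such that for
$\ell\ge\ell_1$ every good pair has the following properties. The layer $\cL$
contains at most $\eps'\ell^d$ points of $X\cup X'$. There are sets $S\subset X$ and
$S'\subset X'$ with $|S|=|S'|$ and
\[
 (X\cup X')\cap Q_\ell\subset S\cup S'\subset Q_\ell\cup\cL ,
\]
such that moving $S$ to the second state and $S'$ to the first increases
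$H_\Lambda+H'_\Lambda$ by at most $\eps'\ell^d$. If this exchange brings a point of
$X$ and a point of $X'$ at distance less than one into the same state, then both
points lie in $\cL$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:static}]
Let $X$ and $X'$ be independent, with laws $\bar F$ and $\bar G$ and with centers $z$
and $z'$. Denote their joint law by $\bfP$. By Proposition~\ref{pro:bounds} we may
assume $\E_G\cE\le KN$ as well.

\emph{Step 1: the pair is good with high probability.}
Both cubes $z+Q_{4\ell}$ and $z'+Q_{4\ell}$ lie in $\Sigma$, except with probability
$C\ell/L$. Averaging over the center shows that $X$ and $X'$ have intensity at most
one. By \eqref{eq:energy} and \eqref{eq:count}, it also shows that the two
quantities in \eqref{eq:goodA} have means at most $C\ell^d$ and
$C\vartheta\ell^d$. By independence, the sum in \eqref{eq:goodC} has mean at most
$|\cL|\,\|f\|_{L^1}$. Choose $M$ so that \eqref{eq:goodA} and \eqref{eq:goodC} all
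hold except with probability $\eps/4$. This choice does not depend on $\vartheta$ or
$\ell$, as long as $\vartheta\ell\ge1$. Then take $\vartheta,\eta,\ell_1$ from
Lemma~\ref{lem:exchange}, with $\eps'=\eps/(2\beta+2)$.

Under \eqref{eq:goodA} we have $|b_R|\le C\sqrt M\eta^{-d/2}$ on $\Lambda$. There
$|b_R|^2$ is thus bounded by a constant times $|b_R|^2/(1+|b_R|)$. Apply
Proposition~\ref{pro:field} to $F$ and to $G$, for which $I(G)=0$. By Markov's
inequality, the probability that the preceding conditions hold but
\eqref{eq:goodB} fails is at most $C_{M,\eta}(\sqrt\delta+1/\ell)$. Choose
$\ell_0\ge\ell_1$ so that $C_{M,\eta}/\ell_0\le\eps/8$ and
$e^{\eps\ell_0^d/2}\ge2$, and fix $\ell\ge\ell_0$.

For small $\varrho>0$, no point of $X$ lies within $\varrho$ of $\partial\Lambda$,
except with probability $\eps/8$. Let $\mathcal G$ be the event that this holds,
that both cubes lie in $\Sigma$, and that the pair is good. For $\delta$ small and
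$N$ large,
\begin{equation}\label{eq:goodprob}
 \bfP(\mathcal G^c)\le3\eps/4 .
\end{equation}

\emph{Step 2: resampling in $\Lambda$.}
On $\mathcal G$, the number $k=|X\cap\Lambda|$ is bounded in terms of $M$ and $\ell$.
Since $f\to\infty$ at the origin, we can decrease $\varrho$ so that the following
holds on $\mathcal G$, by \eqref{eq:goodA}, \eqref{eq:goodC} and the last assertion
of the lemma. Both before and after the exchange, the $k$ points of the first state
in $\Lambda$ are at distance at least $\varrho$ from each other and from
$\partial\Lambda$.

Such $k$-tuples form a compact subset of the open set of $k$-tuples of distinct
interior points of $\Lambda$. This open set is connected because $d\ge2$. We can
therefore cover the compact set by a connected, permutation invariant, finite union
of balls $\Omega_k$, whose closure lies in the open set. All points occurring in
these finitely many sets $\Omega_k$ lie in a closed cube $\Lambda'$ interior to
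$\Lambda$.

By \eqref{eq:phi} and \eqref{eq:goodA}, on $\mathcal G$ we have
$\sup_{\Lambda'}|\nabla\phi|\le A$, with $A$ independent of $N$. Write
$\omega=X\setminus\Lambda$. Call $(z,\omega,k)$ admissible if
$z+Q_{4\ell}\subset\Sigma$ and the above bounds on $k$ and $\nabla\phi$ hold. For
admissible data, let $\gamma$ be the probability measure on $\Omega_k$ with density
proportional to $e^{-\beta H_\Lambda}$. This density is bounded above and below,
uniformly in $N$ and in the data. Hence $\gamma$ satisfies a Poincar\'e inequality
with a uniform constant $C_*$. Let $\psi=\sqrt{F/G}$, viewed as a function of the
points in $\Lambda$. Splitting $\psi$ into its mean and the remainder gives, for
every measurable $B\subset\Omega_k$,
\begin{equation}\label{eq:poincare}
 \int_B\psi^2\,\dd\gamma\le2\gamma(B)\int\psi^2\,\dd\gamma
 +2C_*\int|\nabla\psi|^2\,\dd\gamma .
\end{equation}

Define a measure $\widetilde\bfP$ as follows. Restrict $\bfP$ to admissible data
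with $X\cap\Lambda\in\Omega_k$, and then resample $X\cap\Lambda$ from $\gamma$. Under
$\widetilde\bfP$, the marginal of $X'$ is at most $\bar G$. Put
$\mathcal B=\mathcal G\cap\{X\in\mathcal A\}$, and integrate \eqref{eq:poincare} over
all other variables. A given particle belongs to $z+\Lambda$ with probability at
most $|\Lambda|/N$. Therefore
\begin{equation}\label{eq:resample}
 \bfP(\mathcal B)\le2\widetilde\bfP(\mathcal B)+\frac{C_*|\Lambda|}{2N}I(F)
 \le2\widetilde\bfP(\mathcal B)+\frac\eps4 ,
\end{equation}
after a last reduction of $\delta$.

\emph{Step 3: the exchange.}
Fix the centers, the two exterior configurations, and the numbers $k,k'$ of points
in $\Lambda$. Under $\widetilde\bfP$, the interior sets $Y,Y'$ then have a density
proportional to
\[
 \mathbf1_{\Omega_k}(Y)\,e^{-\beta H_\Lambda(Y)-\beta H'_\Lambda(Y')}
\]
with respect to $\lambda_k\otimes\lambda_{k'}$, where
$\lambda_k=\dd y_1\cdots\dd y_k/k!$. For any $\Psi\ge0$,
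\[
 \iint\Psi(Y,Y')\,\lambda_k(\dd Y)\lambda_{k'}(\dd Y')
 =\int\sum_{Y\subset U,\ |Y|=k}\Psi(Y,U\setminus Y)\,\lambda_{k+k'}(\dd U).
\]
So we may also fix the union $U$, and compare its finitely many splittings.

To each splitting in $\mathcal B$ apply the exchange of Lemma~\ref{lem:exchange}.
The result is a splitting of the same set $U$, with the same $k$ and $k'$. Its first
part lies in $\Omega_k$, by Step 2. Its second state belongs to $\mathcal A$, since
all points in $Q_\ell$ were exchanged. Its weight is at least
$e^{-\beta\eps'\ell^d}$ times the original weight. The original splitting is
determined by the new one outside $\cL$, so the map is at most
$2^{\eps'\ell^d}$ to one. Summing and integrating, we obtain
\[
 \widetilde\bfP(\mathcal B)\le e^{(\beta+1)\eps'\ell^d}\,
 \widetilde\bfP(X'\in\mathcal A)\le e^{\eps\ell^d/2}\,\bar G(\mathcal A).
\]
With \eqref{eq:goodprob} and \eqref{eq:resample}, this proves the proposition.
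\end{proof}

A sharp cut along $\partial Q_\ell$ could leave a surface charge with energy of
order $\ell^d$. This happens, for instance, for a crystal. We therefore cut
gradually across the layer, and then round the fractional particles.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Here $C$ may depend on $M$, but not on $\vartheta,\eta,\ell$, and $\ell$ is large in
terms of $\vartheta$ and $\eta$. We write $\|\cdot\|$ for the norm of $L^2(\Lambda)$
and $\tilde u=\sigma*u$. Put $D=b'-b$ and $\nu_0=\mu'-\mu$, so that
\[
 \dv D=\sigma*\nu_0\ \text{ on }\Lambda,\qquad \|D\|\le C\ell^{d/2},\qquad
 \|\sigma_R*D\|\le2\eta\ell^{d/2}.
\]
By \eqref{eq:goodA} and Cauchy--Schwarz, $\cL$ contains at most $C\vartheta\ell^d$
points.

Choose a smooth $\chi$ with values in $[0,1]$ and
$|\nabla^j\chi|\le C(\vartheta\ell)^{-j}$ for $j=1,2$. We require that $\chi=1$ on
$Q_{\ell+2}$, that $\chi=0$ outside $Q_{(1+\vartheta)\ell}$, and that $\chi=1/2$ on
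the shell $Q_{(1+2\vartheta/3)\ell}\setminus Q_{(1+\vartheta/3)\ell}$. For
$u\in H^1(\Lambda)$ let $v=u\nabla\chi$. Then
\[
 \int v\cdot D=\int v\cdot(\sigma_R*D)+\int(v-\sigma_R*v)\cdot D,\qquad
 \|v-\sigma_R*v\|\le R\|\nabla v\| .
\]
It follows that
\begin{equation}\label{eq:flux}
 \Big|\int u\,\nabla\chi\cdot D\Big|
 \le C\eta\vartheta^{-2}\ell^{d/2}\big(\|\nabla u\|+\ell^{-1}\|u\|\big).
\end{equation}
This is the only place where the smallness of the coarse fields is used. Taking
$u=1$ gives
\begin{equation}\label{eq:imbalance}
 \Big|\int\tilde\chi\,\dd\nu_0\Big|=\Big|\int\nabla\chi\cdot D\Big|
 \le C\eta\vartheta^{-2}\ell^{d-1}.
\end{equation}

\emph{Step 1: balanced weights.}
Take a smooth $w$ with $0\le w\le1$, $|\nabla w|\le C/(\vartheta\ell)$ and
$\int w\ge c\vartheta\ell^d$, supported in the above shell at distance at least one
from its boundary. Then, for large $\ell$,
\[
 \int\tilde w\,\dd\mu=\int w-\int\nabla w\cdot b\ge\tfrac c2\vartheta\ell^d .
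\]
Define weights by $p=\tilde\chi$ on $X'$ and $p=\tilde\chi+s\tilde w$ on $X$, where
\[
 s=\frac{\int\tilde\chi\,\dd\nu_0}{\int\tilde w\,\dd\mu},\qquad
 |s|\le C\eta\vartheta^{-3}\ell^{-1}\quad\text{by \eqref{eq:imbalance}}.
\]
The two states have the same total weight. Since $\tilde\chi=1/2$ on the support of
$\tilde w$, all weights lie in $[0,1]$. They equal one in $Q_\ell$ and vanish outside
$Q_{(1+\vartheta)\ell+1}$.

\emph{Step 2: rounding.}
The points with $0<p<1$ lie in $\cL$. The cubes of $\cL$ are connected through their
faces, since $d\ge2$. A depth-first tour of a spanning tree visits each of them at
most $2d+1$ times. List the fractional points as $y_1,\dots,y_m$, in the order in
which the tour first enters their cubes. Put $e_j=1$ if $y_j\in X'$ and $e_j=-1$ if
$y_j\in X$. Choose $\xi_j\in\{0,1\}$ successively so that
\[
 T_j:=\sum_{i\le j}e_i(\xi_i-p(y_i))\in[-\tfrac12,\tfrac12].
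\]
This is possible because the two candidates for $T_j$ differ by one and enclose
$T_{j-1}$. Let $S$ and $S'$ consist of the points of $X$ and $X'$ that have $p=1$ or
$\xi_j=1$. The total weights agree, so $|S'|-|S|=T_m$. This number is an integer,
and hence it is zero.

The required inclusions hold by construction. Two points of different states are
brought into the same state only if exactly one of them is exchanged. If their
distance is less than one, both then lie in $\cL$.

\emph{Step 3: the transferred charge.}
Let $\nu=\sum_{S'}\delta_x-\sum_S\delta_x$. We claim that for all
$u\in H^1(\Lambda)$,
\begin{equation}\label{eq:transfer}
 \Big|\int\tilde u\,\dd\nu+\int\chi D\cdot\nabla u\Big|\le C\tau\ell^{d/2}\|\nabla u\|,
 \qquad \tau=\sqrt\vartheta+\eta\vartheta^{-3}+\frac1{\vartheta\ell}.
\end{equation}
Since $\nu$ has total mass zero, we may assume that $u$ has mean zero on $\Lambda$.
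Then $\|u\|\le C\ell\|\nabla u\|$. Decompose
\begin{align*}
 \int\tilde u\,\dd\nu={}&\sum_je_j(\xi_j-p(y_j))\,\tilde u(y_j)
 -s\int\tilde w\tilde u\,\dd\mu\\
 &+\int\big(\tilde\chi\tilde u-\sigma*(\chi u)\big)\,\dd\nu_0
 +\int\chi u\,\dv D .
\end{align*}

By summation by parts and $T_m=0$, the first term is at most
$\frac12\sum_{j<m}|\tilde u(y_j)-\tilde u(y_{j+1})|$ in absolute value. Join
consecutive points along the tour. The resulting path has length at most
$C(1+n_q)$ in a cube $q$, where $n_q$ counts the points of $X\cup X'$ in $q$. Also
$\sup_q|\nabla\tilde u|\le C\|\nabla u\|_{L^2(q+B(0,1))}$. By \eqref{eq:goodA}, the
first term is therefore bounded by
\[
 C\Big(\sum_{q\subset\cL}(1+n_q)^2\Big)^{1/2}\|\nabla u\|
 \le C\sqrt\vartheta\,\ell^{d/2}\|\nabla u\| .
\]
The second term is bounded by
$C|s|\,\|n\|\,\|u\|\le C\eta\vartheta^{-3}\ell^{d/2}\|\nabla u\|$. For the third, the
$L^1$ Poincar\'e inequality on a ball gives
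\[
 |\tilde\chi\tilde u-\sigma*(\chi u)|(x)\le\frac C{\vartheta\ell}\int_{B(x,1/2)}|\nabla u| .
\]
So this term is bounded by $C(\vartheta\ell)^{-1}\|n+n'\|\,\|\nabla u\|$, where
$\|n+n'\|\le C\ell^{d/2}$. The last term equals
$-\int\chi D\cdot\nabla u-\int u\nabla\chi\cdot D$, and \eqref{eq:flux} applies. This
proves \eqref{eq:transfer}.

\emph{Step 4: the energy.}
The exchange adds $\nu$ to the first state and $-\nu$ to the second. Let
$u_\nu=g*\sigma*\nu$. Since $\nu$ is neutral,
\[
 W^2:=\iint g_1\,\dd\nu\,\dd\nu=\int\tilde u_\nu\,\dd\nu=\int_{\R^d}|\nabla u_\nu|^2 .
\]
By \eqref{eq:move}, the change of $H_\Lambda+H'_\Lambda$ is
\[
 \int\sigma*(h-h')\,\dd\nu+W^2+\Delta_f+\Delta'_f .
\]
Assume $\tau\le1$. As $\nabla(h-h')=D$, \eqref{eq:transfer} bounds the first term
above by $-\int\chi|D|^2+C\tau\ell^d$. Applied to $u_\nu$, it gives
$W\le\|\chi D\|+C\tau\ell^{d/2}$, and so $W^2\le\int\chi^2|D|^2+C\tau\ell^d$. Since
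$\chi^2\le\chi$, the two volume terms have a nonpositive sum.

Finally, $f\ge0$, so only newly formed pairs can increase the short-range energy.
By Step 2 and \eqref{eq:goodC}, $\Delta_f+\Delta'_f\le M\vartheta\ell^d$. The total
change is thus at most $C\tau\ell^d$. Choose first $\vartheta$, then $\eta$, and then
$\ell_1$.
\end{proof}

\subsection{The local statistics}

For a measurable $\Phi$ with $|\Phi|\le1$, determined by the points in $Q_r$, write
\[
 A_\ell(X)=\ell^{-d}\int_{Q_\ell}\Phi(X-y)\,\dd y,\qquad
 \Phi_N(X)=\frac1N\int_\Sigma\Phi(X-z)\,\dd z .
\]
Then $A_\ell$ is determined by the points in $Q_{\ell+r}$, and
\begin{equation}\label{eq:averages}
 \Phi_N(X)=\frac1N\int_\Sigma A_\ell(X-z)\,\dd z+O(\ell/L).
\end{equation}
We use the following inequality of Pemantle and Peres \cite[Section 3]{PP}.
Consider a determinantal process with Hermitian kernel and finite mean number $m$
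of points. If a functional $Z$ changes by at most one when a point is added or
removed, then
\begin{equation}\label{eq:PP}
 \bfP(|Z-\E Z|\ge a)\le5\exp\Big(-\frac{a^2}{16(a+2m)}\Big),\qquad a>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{pro:bounds}, $\E_{F_t}\cE\le CN$ for all $t\ge1$. Take $\ell_0$,
$\delta$ and $N_0$ from Proposition~\ref{pro:static}, with this constant in place of
$K$. Then \eqref{eq:comparison} holds outside the set
\[
 [0,1]\cup\{t\ge1:I(F_t)>\delta N\}.
\]
By \eqref{eq:bounds}, its measure is at most $T=1+C/\delta$.

Now let $d=2$ and $\beta=4\pi$. Then $G$ is determinantal, with kernel
\[
 \mathcal K_N(x,y)=e^{-\pi(|x|^2+|y|^2)/2}\sum_{k<N}\frac{(\pi x\bar y)^k}{k!}.
\]
The difference $\mathcal K_\infty-\mathcal K_N$ is a positive semidefinite kernel.
Its value at $(x,x)$ is the probability that a Poisson variable of mean $\pi|x|^2$
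is at least $N$. Since $\pi L^2=N$, the difference tends to zero uniformly for
$x,y\in B(0,\theta L)$, for each $\theta<1$. All correlation functions are bounded by
one. The inclusion--exclusion formula and the stationarity of $\Gin$ then show that
\begin{equation}\label{eq:TV}
 \bar G\to\Gin\quad\text{in total variation on every fixed cube.}
\end{equation}

Adding a point changes $\ell^2A_\ell$ by at most $2r^2$. Apply \eqref{eq:PP} to
$\Gin$ restricted to $Q_{\ell+r}$. For $\ell\ge r$ we get
\begin{equation}\label{eq:conc}
 \Gin(\mathcal A)\le5e^{-c\ell^2},\qquad \mathcal A=\{|A_\ell-\Gin(\Phi)|>\eps\},
\end{equation}
where $c>0$ depends only on $\eps$ and $r$. Use \eqref{eq:comparison} on the cube
$Q_{\ell+r}$, with $\min(\eps,c/8)$ in place of $\eps$. Outside the exceptional set
of times,
\[
 \bar F_t(\mathcal A)\le e^{c\ell^2/2}\big(5e^{-c\ell^2}+o_N(1)\big)+\eps\le3\eps ,
\]
if we choose first $\ell$ and then $N_0$ large. These choices and the exceptional
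set do not depend on $\Phi$. By \eqref{eq:averages},
\[
 \E|\Phi_N(X(t))-\Gin(\Phi)|\le7\eps+C\ell/L .
\]
This proves \eqref{eq:ginibre} after renaming $\eps$. The last assertion follows,
because $\bar F_t(\Phi)=\E\Phi_N(X(t))$ and $T/T_N\to0$.
\end{proof}

At general $d$ and $\beta$, the equilibrium values of $\Phi$ are described by the
convex function
\[
 P_\Phi(s)=\limsup_{\ell\to\infty}\limsup_{N\to\infty}
 \ell^{-d}\log\bar G\big(e^{s\ell^dA_\ell}\big).
\]
The interval $J_\Phi=[P'_\Phi(0-),P'_\Phi(0+)]$ is a single point unless $P_\Phi$ has
a corner at zero, that is, unless there is a first-order transition in the
direction $\Phi$.

\begin{proposition}\label{pro:tangent}
Assume \eqref{eq:initial}. For every $\Phi$ as above and every $\eps>0$ there are
$T$ and $N_0$ such that, for $N\ge N_0$,
\[
 \E\dist\big(\Phi_N(X(t)),J_\Phi\big)\le\eps
\]
for all $t\ge0$ outside a set of measure at most $T$.
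\end{proposition}

\begin{proof}
Choose $s>0$ with $P_\Phi(s)<s(P'_\Phi(0+)+\eps/2)$, and argue symmetrically for
negative $s$. The exponential Markov inequality gives $c>0$ such that, for all large
$\ell$,
\[
 \limsup_{N\to\infty}\bar G\big(\dist(A_\ell,J_\Phi)>\eps\big)\le2e^{-c\ell^d}.
\]
Use this in place of \eqref{eq:TV} and \eqref{eq:conc} in the preceding proof, and
apply \eqref{eq:comparison} with $\min(\eps,2^{-d-1}c)$. Conclude with
\eqref{eq:averages} and the convexity of $\dist(\cdot,J_\Phi)$.
\end{proof}

We finish with the infinite system. A \emph{stationary Gibbs state of finite energy}
is a jointly stationary pair $(X,b)$, where $X$ is a simple point process and $b$ is
a smooth gradient field with $\dv b=\sigma*\mu-1$, having two properties. First,
\[
 \E|b(0)|^2+\E\sum_{x\in X\cap Q_1}\ \sum_{y\in X\setminus\{x\}}f(x-y)<\infty,
 \qquad \lim_{R\to\infty}\E|b_R(0)|^2=0 .
\]
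The limit says that there is no constant applied field. Second, the canonical DLR
equations hold in every cube $\Lambda$. That is, given $X\setminus\Lambda$, the
number $|X\cap\Lambda|$ and the exterior field
$b+\nabla g*\sigma*(\mathbf1_\Lambda\mu)$, the points in $\Lambda$ have density
proportional to $e^{-\beta H_\Lambda}$.

\begin{proposition}\label{pro:unique}
If $d=2$ and $\beta=4\pi$, then the point process of every stationary Gibbs state of
finite energy has law $\Gin$.
\end{proposition}

\begin{proof}
Stationarity and the equation for $\dv b$ show that $X$ has intensity one. The bound
on the pair sum then gives $\E n(0)^2<\infty$. Repeat the proof of
Proposition~\ref{pro:static} with this state in place of $\bar F$. Step 1 follows
from stationarity and from $\E|b_R(0)|^2\to0$. Step 2 is not needed, since the
conditional law in $\Lambda$ is exactly Gibbsian. Step 3 is unchanged, except that we
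also condition on the exterior field.

Let $N\to\infty$ and use \eqref{eq:TV}. For every $\eps>0$, all large $\ell$ and all
$\mathcal A$ determined by the points in $Q_\ell$, we obtain
\[
 \bfP(X\in\mathcal A)\le e^{\eps\ell^2}\Gin(\mathcal A)+\eps .
\]
By \eqref{eq:conc}, $A_\ell(X)\to\Gin(\Phi)$ in probability. Stationarity gives
$\E\Phi(X)=\E A_\ell(X)$. Hence $\E\Phi(X)=\Gin(\Phi)$ for every bounded local $\Phi$.
\end{proof}

\end{document}
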